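# Localization in the quantum kicked rotor with singular potential at all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum kicked rotor with quadratic dispersion and a kick potential that may have singularities of type $|\theta|^\alpha$. For every $\alpha>0$, every kick strength and almost every frequency, we prove pure point spectrum, power-law localization and dynamical localization. This establishes the localized side of the transition predicted by García-García and Wang. The regularity threshold is sharp: at $\alpha=0$, the sawtooth potential gives purely continuous spectrum.

## 1. Introduction

The kicked rotor of Casati, Chirikov, Izrailev and Ford [CCIF79] is the standard test of what remains of classical chaos after quantization. Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$, and identify $L^2(\mathbb T)$ with $\ell^2(\mathbb Z)$ through the basis $\delta_n=e(n\theta)$. The evolution over one period is the Floquet operator
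$$U=U_{\omega,y}=DK,\qquad D\delta_n=e(\omega n^2+yn)\,\delta_n,\qquad K=e^{-iV(\theta)}. \tag{1.1}$$
Here $V$ is the real kick potential, $\omega$ the frequency and $y$ the quasi-momentum. The original model has $y=0$ and $V=\kappa\cos2\pi\theta$. Fishman, Grempel and Prange [FGP82] attributed the observed suppression of diffusion to Anderson localization in the variable $n$. Some frequencies must be excluded, since continuous spectrum can occur for irrational $\omega$ [CG84].

A singularity $V\sim\kappa|\theta|^\alpha$ produces hopping of size $|n|^{-1-\alpha}$. From numerical experiments and scaling theory, García-García and Wang [GW05, GW08] predicted power-law localization for all $\alpha>0$ and an Anderson transition at $\alpha=0$. See [CL26] for a recent field-theoretic treatment.

The rigorous results we know of are the following.

- Bourgain [Bou02] proved localization for (1.1) with a small analytic kick and typical parameters; see also [SY19].
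- Shi and Wen [SW23], motivated by [GW05], treated power-law hopping. Their theorem concerns the *linear* rotor, with small hopping of decay exponent larger than $1+\tau$, where $\tau>1$ is the Diophantine exponent. Cao, Shi and Wang [CSW26] lowered this exponent to $\tau$, still for linear phases and small hopping.
- Shi and Wen [SW26] proved localization at all couplings for the *nearest-neighbor* operator $\lambda\Delta+\tan\pi(x+n^2\omega)$.
- For independent random potentials, Jiang and Shi [JS26a] proved localization at every disorder for decay exponents above $3/2$; see also [JS26b].

To our knowledge, no localization theorem was available for the quadratic rotor with a non-analytic kick, even a small one. We prove such a theorem for the whole range $\alpha>0$ and for kicks of any size.

### 1.1. Main results

For $\alpha\ge0$, let $\mathscr B_\alpha$ be the set of real $V\in L^1(\mathbb T)$ such that
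$$\inf_{\deg f\le \ell}\|V-f\|_{L^1}\le C\ell^{-1-\alpha}\qquad(\ell\ge1),$$
where $f$ runs over trigonometric polynomials. This is the Besov space $B^{1+\alpha}_{1,\infty}$. For $\alpha>0$ it contains $\kappa|\sin\pi\theta|^\alpha$ for every $\kappa$, all $C^{1+\alpha}$ functions, and every real $V$ with $|\hat V(n)|\le C|n|^{-3/2-\alpha}$. For $0<\alpha\le1$ it contains $\kappa\|\theta\|_{\mathbb T}^\alpha$, the potential of [GW05].

We write $\omega\in\mathrm{DC}_{\tau,\gamma}$ if $\|n\omega\|_{\mathbb T}\ge\gamma|n|^{-\tau}$ for all $n\ne0$, and put $\langle n\rangle=\max\{1,|n|\}$. We consider two settings, each with a single parameter $p\in\mathbb T$.

- **(I)** $y$ is arbitrary and fixed, for instance $y=0$, and $p=\omega$.
- **(II)** $\omega\in\mathrm{DC}_{\tau,\gamma}$ is fixed, and $p=y$.

#### 1.1.1. Power-law localization

**Theorem 1.1.** *Let $\alpha>0$ and $V\in\mathscr B_\alpha$. In both settings, for almost every $p$, the operator $U$ has an orthonormal basis of eigenfunctions $\varphi$ satisfying*
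$$\sum_n\langle n\rangle^{2s}|\varphi(n)|^2<\infty\qquad\text{for all }s<\alpha .$$

**Remark 1.1.** There is no smallness assumption on $V$. The theorem implies that every orbit $U^t\psi$ is almost periodic. The exponent $\alpha$ is the one suggested by first-order perturbation theory, since among $L$ sites the smallest denominator has size about $1/L$.

#### 1.1.2. Dynamical localization

**Theorem 1.2.** *Under the same assumptions there is $q>0$, depending only on $\alpha$ (and on $\tau$ in setting (II)), such that for almost every $p$ and every finitely supported $\psi$,*
$$\sup_{t\in\mathbb Z}\sum_n\langle n\rangle^{q}|(U^t\psi)(n)|^2<\infty .$$

**Remark 1.2.** Our $q$ is small, and we do not prove that the kinetic energy ($q=2$) is bounded. For $V=\kappa|\sin\pi\theta|^\alpha$ with $\alpha\le1/2$ and $\kappa\ne0$, the kinetic energy of $U\delta_0$ is already infinite.

#### 1.1.3. The critical exponent

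**Theorem 1.3.** *Let $V(\theta)=-2\pi\kappa\theta$ for $0\le\theta<1$, with $\kappa\in\mathbb R\setminus\mathbb Z$. For every $\omega$ and almost every $y$, the operator $U_{\omega,y}$ has no eigenvalues.*

**Remark 1.3.** This potential has bounded variation, so it lies in $\mathscr B_0$. By Fubini's theorem, Theorem 1.1 therefore fails at $\alpha=0$ in both settings, even for arbitrarily small kicks. We do not treat the logarithmic singularity or the negative powers that also appear in [GW05].

### 1.2. Structure of the paper

Section 2 collects preliminaries. In §3 we exclude ballistic transport by applying Jensen's formula in $y$. In §4 we deduce that the lattice contains many *barriers*, which are cuts whose commutator with $U$ is small in trace norm. An iteration makes this smallness polynomial. Theorems 1.1, 1.2 and 1.3 are proved in §5, §6 and §7. The appendix contains the weighted estimates.

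Several ideas have well-known origins. The use of Jensen's formula follows Herman [Her83]. That persistent transport should be reflectionless is the principle behind Kotani theory [Kot84]. The end of §3 is a form of Guarneri's argument [Gua89]. Lemma 2.2 is a variant of the weak $L^1$ bound for dissipative operators [AENSS06], and Lemma 2.3 is a form of spectral averaging [SiW86]. The rank-one identity in §7 is the one underlying the Ruijsenaars–Schneider ensembles [BGS09].

## 2. Preliminaries

### 2.1. Notation

For $A\subset\mathbb R$, $1_A$ is the projection onto $\ell^2(A\cap\mathbb Z)$. Supports always refer to the variable $n$. We put $\hat n\delta_n=n\delta_n$, $P_n=1_{[n,\infty)}$, $P=P_0$ and $P^\perp=1-P$. Functions of $\theta$ act by multiplication.

Constants never depend on the scales $\ell,L,\eta$ or on $x,y$. Exponents depend only on $\alpha$, $\tau$ and explicitly chosen parameters.

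For $0<\eta\le\frac12$, $r=1-\eta$ and $x\in\mathbb T$, set
$$z_n=r\,e(x+\omega n^2+yn),\qquad Z=\operatorname{diag}(z_n),\qquad G_J=(1-1_JZK)^{-1},\qquad G=G_{\mathbb Z}.$$
The operator $G_J$ acts on all of $\ell^2(\mathbb Z)$ but involves only the $z_n$ with $n\in J$. If $\|T\|<1$ and $F=(1-T)^{-1}$, then
$$2\operatorname{Re}F-1=F(1-TT^*)F^*. \tag{2.1}$$
In particular, $0\le\eta\,G_JG_J^*\le2\operatorname{Re}G_J$.

Define the spectral measure $\mu_m$ by $\langle\delta_m,U^t\delta_m\rangle=\int e(-tx)\,d\mu_m(x)$. Its Poisson integral is
$$u_m=2\operatorname{Re}\langle\delta_m,G\delta_m\rangle-1=(1-r^2)\|G\delta_m\|^2 .$$
With $S\delta_n=\delta_{n+1}$ we have the covariance relation
$$S^{-n}\,e(x)U_{\omega,y}\,S^n=e(x+\omega n^2+yn)\,U_{\omega,y+2n\omega}. \tag{2.2}$$
Let $\mathbb E$ denote integration over $(x,y)\in\mathbb T^2$ at fixed $\omega$, and put
$$\sigma(\eta)=\mathbb E\min\{1,u_0\}.$$
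By (2.2), $u_0$ may be replaced here by any $u_n$.

### 2.2. A weight adapted to the singularities

Until §7 we assume $V\in\mathscr B_\alpha$ with $\alpha>0$. Since Theorem 1.1 concerns $s<\alpha$, we may decrease $\alpha$ by an arbitrarily small amount. For a weight $v(\theta)$, write $\|\psi\|_v^2=\int v|\psi|^2\,d\theta$.

An *$\ell$-cutoff* is an operator $X=\chi(\hat n)$, where $\chi$ rises from $0$ to $1$ on one interval, falls back to $0$ on another, and is constant elsewhere. These two *transition intervals* have length at most $\ell$, and $|\chi^{(j)}|\le C\ell^{-j}$ for $j\le3$.

**Lemma 2.1.** *After an arbitrarily small decrease of $\alpha$, there is $w\in L^1(\mathbb T)$, $w\ge1$, such that the following hold for $\ell\ge1$, with $v=v_\ell=\min\{1,w/\ell\}$.*

1. *We have $V'\in L^1$ and $|\hat K(n)|+|\hat V(n)|\le C\langle n\rangle^{-1-\alpha}$. The operators $[P,V]$ and $[P,K]$ are trace class, and $\|[P,K]1_{|n|>k}\|_{\rm tr}\le Ck^{-\alpha}$.*
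2. *Projections onto intervals and $\ell$-cutoffs are uniformly bounded on $L^2(w)$ and on $L^2(v)$.*
3. *If the supports of $\phi,\psi$ are at distance at least $c\ell$, then $|\langle\phi,K\psi\rangle|\le C\ell^{-\alpha}\|\phi\|_v\|\psi\|_v$.*
4. *Let $X$ be an $\ell$-cutoff, and let $A$ be a union of two intervals containing the $c\ell$-neighborhoods of its transition intervals. Then*
$$|\langle\phi,[X,K]\psi\rangle|\le C\|\phi\|_v\big(\|1_A\psi\|_v+\ell^{-\alpha}\|\psi\|_v\big).$$

The proof is in the appendix. We will also use the elementary facts
$$\|\psi\|_{v_\ell}\le\ell^{-1/2}\|\psi\|_w,\qquad \operatorname{tr}(1_Aw1_A)=|A|\int w,\qquad\|1_A\psi\|_w\le C|A|^{1/2}\|\psi\|$$
for finite $A\subset\mathbb Z$.

By Jaffard's theorem [Jaf90], if an invertible operator on $\ell^2(\mathbb Z)$ has entries $O(\langle m-n\rangle^{-1-\alpha})$, so does its inverse. Hence $G\delta_m\in\ell^1\subset L^2(w)$.

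### 2.3. Holomorphic majorants

**Lemma 2.2.** *Let $W\ge0$ be trace class, $\lambda>0$ and $J$ finite. There is a holomorphic function $g$ of $(z_n)_{n\in J}$ in the unit polydisc such that*
$$|g|\le1,\qquad\operatorname{Re}g\ge0,\qquad0\le g(0)\le\operatorname{tr}W/\lambda,$$
*and $\operatorname{Re}g\ge\frac15$ wherever $\|W^{1/2}G_JW^{1/2}\|\ge\lambda$. Moreover,*
$$\operatorname{mes}\{x:\|W^{1/2}G\delta_0\|>\lambda\}\le5(1+\operatorname{tr}W)/\lambda. \tag{2.3}$$

*Proof.* Put $F=\lambda^{-1}W^{1/2}G_JW^{1/2}$ and $T=F(1+F)^{-1}$. Since $\operatorname{Re}F\ge0$, we have $\operatorname{Re}T\ge T^*T$. If $\|F\|\ge1$, then $\|T\|\ge\frac12$, so $\operatorname{Re}\operatorname{tr}T\ge\frac14$. The function $g=\operatorname{tr}T/(1+\operatorname{tr}T)$ has the required properties.

For (2.3), use the same construction with $J=\mathbb Z$ and $W+\langle\delta_0,\cdot\rangle\delta_0$, and apply the mean value property in the variable $re(x)$. ∎

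Holomorphic functions attached to separated sets are exactly uncorrelated. Let $h(n)=n^2$ if $p=\omega$, and $h(n)=n$ if $p=y$. Let $\Phi_N$ be the Fejér kernel. Its frequencies lie in $(-N,N)$, and $\Phi_N(p)\ge cN$ for $|p|\le1/(2N)$.

**Lemma 2.3.** *Let $I,J$ be finite with $\min_Jh-\max_Ih\ge N$. Let $f$ and $g$ be holomorphic functions of $(z_n)_{n\in I}$ and $(z_n)_{n\in J}$ in the unit polydiscs. For every $p_0$,*
$$\iint\operatorname{Re}f\,\operatorname{Re}g\ \Phi_N(p-p_0)\,dx\,dp=\operatorname{Re}f(0)\operatorname{Re}g(0).$$

*Proof.* The Taylor series converge absolutely because $|z_n|=r<1$. The $x$-average of $fg$ is $f(0)g(0)$. In $\bar fg$, only products of two monomials of equal degree $k$ survive the $x$-average. For $k\ge1$ such a product has $p$-frequency at least $kN$, so it integrates to zero against $\Phi_N$. ∎

## 3. Absence of ballistic transport

**Theorem 3.1.** *For every $\omega$, $\sigma(\eta)\to0$ as $\eta\to0$.*

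The first lemma limits the number of states that can cross the origin almost perfectly.

**Lemma 3.2.** *Let $B=B_{x,y}$ be a measurable family of contractions with $PB=0$ and $\mathbb E\|B\|_{\rm HS}^2<\infty$. For all $\lambda>0$ and $t\ge1$,*
$$\lambda\,\mathbb E\|B\|_{\rm HS}^2\le Ct+e^\lambda\,\mathbb E\|P^\perp U^tB\|_{\rm HS}^2,$$
*where $C$ depends only on $V$.*

*Proof.* The operator $H=PKP^\perp$ is Hilbert–Schmidt. We claim that $\|H\|<1$. Otherwise there is $u\ne0$ with $Pu=0$ and $P^\perp Ku=0$. Split $V=V_-+V_+$ into negative and nonnegative frequencies; both parts have absolutely convergent Fourier series. In the identity $e^{-iV_-}u=e^{iV_+}Ku$, the left side has only negative frequencies and the right side only nonnegative ones. Thus $u=0$, a contradiction. Consequently $\det(1-H^*H)>0$.

Let $V_N=1_{[-N,N]}V1_{[-N,N]}$, $K_N=e^{-iV_N}$ and $U_N=DK_N$. Then $K_N\to K$ strongly. By Duhamel's formula, $[P,K_N]\to[P,K]$ in Hilbert–Schmidt norm. For $I=[-N,-1]$ it follows that
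$$|\det(K_N)_{I,I}|^2\to\det(1-H^*H)>0.$$

The Cauchy–Binet formula gives
$$\det(U_N^t)_{I,I}=\sum\ \prod_{j=0}^{t-1}e\Big(\sum_{n\in I_j}(\omega n^2+yn)\Big)\det(K_N)_{I_j,I_{j+1}},$$
where $I_0=I_t=I$ and the other $I_j$ run over the $N$-element subsets of $[-N,N]$. This is a trigonometric polynomial in $y$. Its lowest frequency arises only when all $I_j$ equal $I$, and the corresponding coefficient has modulus $|\det(K_N)_{I,I}|^t$.

Put $T=(U_N^t)_{I,I}^*(U_N^t)_{I,I}$, so that $0\le T\le1$. For large $N$, Jensen's inequality yields $\mathbb E\operatorname{tr}(-\log T)\le Ct$. Since $-\log s\ge\max\{0,\lambda-e^\lambda s\}$ on $(0,1]$ and $\|B\|\le1$,
$$\operatorname{tr}(-\log T)\ge\operatorname{tr}\big(B^*1_I(-\log T)1_IB\big)\ge\lambda\|1_IB\|_{\rm HS}^2-e^\lambda\|1_IU_N^t1_IB\|_{\rm HS}^2 .$$
Take expectations and let $N\to\infty$. ∎

Let $\mathcal M$ be the von Neumann algebra of bounded measurable families satisfying $S^*A_{x,y}S=A_{x+y+\omega,\,y+2\omega}$. It contains $e(x)U$ and the bounded functions of $\theta$. The functional $\mathcal T(A)=\mathbb E\langle\delta_0,A\delta_0\rangle$ is a faithful normal tracial state on $\mathcal M$. It is invariant under the automorphism $\mathsf a(A)=U^*AU$.

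Applying this invariance to $\min\{w,k\}$ and letting $k\to\infty$, we get $\mathbb E\|U^t\delta_0\|_w^2=\int w$. By Parseval's identity in $x$,
$$(1-r^2)\,\mathbb E\|G\delta_0\|_w^2=\int w. \tag{3.1}$$

By the mean ergodic theorem in $L^2(\mathcal T)$ and density, the averages $Q_k=\frac1k\sum_{j<k}\mathsf a^j(-V')$ converge in $L^1(\mathcal T)$. Their limit $Q$ is self-adjoint and $\mathsf a$-invariant, with $\mathcal T(Q)=0$. It is the asymptotic velocity, in the following sense.

**Lemma 3.3.** *Let $\Pi$ be a spectral projection of $Q$. As $t\to\infty$, the $\mathbb E$-averaged distribution of $2\pi\hat n/t$ in the vector $U^t\Pi\delta_0$ converges weakly to the measure $\Delta\mapsto\mathcal T(\Pi\,1_\Delta(Q))$.*

*Proof.* Let $T_a=e(a\hat n)$ and $k_a=U^*T_aUT_a^*=\overline K\,K(\cdot+a)$. Then $k_a=1-iaV'+o(a)$ in $L^1$, and
$$\mathcal U_t(a):=U^{-t}T_aU^tT_a^*=\mathsf a^{t-1}(k_a)\cdots\mathsf a(k_a)\,k_a .$$
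For fixed $k$, as $a\to0$, we have in $L^1(\mathcal T)$
$$\mathcal U_k(a)=1+iakQ_k+o(a),\qquad e^{iakQ}=1+iakQ+o(a).$$
The first expansion holds because the factors are unitaries tending to $1$ in $L^2(\mathcal T)$.

Split the product $\mathcal U_t(\xi/t)$ into blocks of $k$ factors and use the invariance of $Q$. Telescoping gives
$$\limsup_{t\to\infty}\|\mathcal U_t(\xi/t)-e^{i\xi Q}\|_{L^1(\mathcal T)}\le|\xi|\,\|Q_k-Q\|_{L^1(\mathcal T)}.$$
The right side tends to zero as $k\to\infty$. The characteristic function of our distribution is $\mathbb E\langle\Pi\delta_0,\mathcal U_t(\xi/t)T_{\xi/t}\Pi\delta_0\rangle$, which therefore converges to $\mathcal T(\Pi e^{i\xi Q})$. Lévy's continuity theorem finishes the proof. ∎

*Proof of Theorem 3.1.* We first show that $Q=0$. If not, then since $\mathcal T(Q)=0$ there is $a>0$ with $\Pi=1_{(6\pi a,\infty)}(Q)\ne0$. Lemma 3.3 gives $\mathbb E\|1_{n\le2at}U^t\Pi\delta_0\|^2\to0$. Also $\mathbb E\|1_{n\ge at}\Pi\delta_0\|^2\to0$. By covariance, the contraction $B=P^\perp\Pi1_{[-2at,-at]}$ satisfies
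$$\mathbb E\|B\|_{\rm HS}^2=at\,\mathcal T(\Pi)+o(t),\qquad\mathbb E\|P^\perp U^tB\|_{\rm HS}^2=o(t).$$
Lemma 3.2 then gives $\lambda a\mathcal T(\Pi)\le C$ for every $\lambda$, which is impossible.

Thus $Q=0$, and Lemma 3.3 with $\Pi=1$ shows that $\mathbb E\|1_{|n|>\delta t}U^t\delta_0\|^2\to0$ for every $\delta>0$. It follows that, as $\eta\to0$,
$$(1-r^2)\,\mathbb E\|1_{|n|>\delta/\eta}G\delta_0\|^2=(1-r^2)\sum_{t\ge0}r^{2t}\,\mathbb E\|1_{|n|>\delta/\eta}U^t\delta_0\|^2\to0 .$$
On the other hand, (2.3) gives $\|1_{|n|\le\delta/\eta}G\delta_0\|^2\le\lambda^2\delta/\eta$ outside a set of measure $C/\lambda$. Hence $\limsup\sigma(\eta)\le2\lambda^2\delta+C/\lambda$. Let $\delta\to0$ and then $\lambda\to\infty$. ∎

## 4. The barrier iteration

In this section $\omega\in\mathrm{DC}_{\tau,\gamma}$, except for the perturbed parameters in Lemma 4.3.

### 4.1. Construction of barriers

**Definition 4.1.** An *$(\varepsilon,\rho)$-barrier* at the site $n$ is a self-adjoint operator $X=P_n+Y$ such that $\|Y\|\le1$, $Y=1_{\mathcal N}Y1_{\mathcal N}$ for the window $\mathcal N=[n-\rho,n+\rho]$, and
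$$\|U^*XU-X\|_{\rm tr}\le\varepsilon.$$
We say that $\omega$ has property $\mathbf B(\varepsilon,\rho)$ if, for every $y$, every interval of length $\rho$ contains the site of such a barrier.

We record how a barrier responds to a change of parameters. Suppose $(\omega,y)$ is changed by $(\Delta\omega,\Delta y)$, where $|2j\Delta\omega+\Delta y|\le\delta$ on $\mathcal N$. Since $D^*XD=P_n+D^*YD$, and $D^*YD$ depends only on phase differences within $\mathcal N$, the operator $U^*XU$ changes by
$$K^*EK,\qquad\text{where }E=E^*=1_{\mathcal N}E1_{\mathcal N}\text{ and }\|E\|\le C\rho\delta. \tag{4.1}$$

**Lemma 4.2.** *There are exponents $c_1,C_1>0$ such that, for every $0<\eta\le\frac12$, $\omega$ has property $\mathbf B(C\varsigma^{c_1},C\eta^{-C_1})$ with $\varsigma=\max\{\sigma(\eta),\eta\}$.*

*Proof.* Put $\mathcal J=U^*PU-P=K^*[P,K]$ and $\widetilde P=(1-r^2)\sum_{t\ge0}r^{2t}U^{-t}PU^t$. Then
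$$U^*\widetilde PU-\widetilde P=\int T\,dx,\qquad T=(1-r^2)\,G^*\mathcal JG .$$
The operator $G^*U^*G^{-1}$ is unitary, and $re(x)\,G[P,U]G=[P,G]$. Hence $\|T\|\le8$.

Let $\mathcal J_k=1_{[-k,k]}\mathcal J1_{[-k,k]}$ with $k\ge1$, and write $T=T_k+T'$ according to $\mathcal J=\mathcal J_k+(\mathcal J-\mathcal J_k)$. By Lemma 2.1(1),
$$\int\|T'\|_{\rm tr}\,dx\le\|\mathcal J-\mathcal J_k\|_{\rm tr}\le Ck^{-\alpha}.$$
We have $\|T_k\|_{\rm tr}\le\sum_{|n|\le k}u_n$. Since $T_k=T-T'$ has rank at most $3k$, we also have $\|T_k\|_{\rm tr}\le24k+\|T'\|_{\rm tr}$. Therefore
$$\mathbb E\|U^*\widetilde PU-\widetilde P\|_{\rm tr}\le Ck^2\sigma(\eta)+Ck^{-\alpha}.$$
Taking $k=\varsigma^{-1/4}$, we find $y_*$ at which this trace norm is at most $C\varsigma^{c_1}$, with $c_1=\min\{\alpha,1\}/4$.

Next we truncate $\widetilde P-P=\sum_{t\ge0}r^{2t+2}U^{-t}\mathcal JU^t$. The decay of $\hat K$ and Schur's test give $\|[\chi(\hat n/\rho),U^t]\|\le Ct\rho^{-c_1}$ for a fixed smooth bump $\chi$. Hence $\|1_{|n|\le\rho/2}U^t1_{|n|>\rho}\|\le Ct\rho^{-c_1}$. Together with Lemma 2.1(1), this yields
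$$\|(\widetilde P-P)1_{|n|>\rho}\|_{\rm tr}\le C\eta^{-2}\rho^{-c_1}.$$
For $\rho=\eta^{-3/c_1}$, the operator $Y=1_{[-\rho,\rho]}(\widetilde P-P)1_{[-\rho,\rho]}$ thus defines a $(C\varsigma^{c_1},\rho)$-barrier at $0$ for $y=y_*$.

By (4.1), it remains a barrier, with a larger $C$, whenever $|y-y_*|\le\eta\rho^{-2}$. By the Diophantine condition, for any $y$, every interval of length $C(\rho^2/\eta)^\tau$ contains an $n$ with $\|y+2n\omega-y_*\|_{\mathbb T}\le\eta\rho^{-2}$. Now apply (2.2). ∎

### 4.2. Decay inside a block

Fix an integer $R\ge1$; constants may now depend on $R$.

**Lemma 4.3.** *Let $\ell$ be large. Let $A\subset J$ be intervals with $|J|\le5\ell$ and $\operatorname{dist}(A,J^c)\ge\ell/2$. Suppose that $\omega_0$ has property $\mathbf B(\varepsilon,\rho)$, where $1\le\rho\le\ell^{1/4}$ and $\varepsilon\ge\ell^{-1/2}$, and fix $y_0$. There are operators $W,W'\ge0$ of trace at most $C$ with the following property.*

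*Let $(\omega,y)$ satisfy $|2n(\omega-\omega_0)+y-y_0|\le C/\ell$ on $J$. Let $x,\eta$ be such that*
$$\Lambda:=1+\|W^{1/2}G_JW^{1/2}\|\le1/\varepsilon.$$
*Then for every $\psi\in L^2(w)$, with $\xi=1_J(\psi-ZK\psi)$,*
$$\|1_A\psi\|_w\le C\Big(\ell^{1/2}(\Lambda\varepsilon)^R\|W'^{1/2}\psi\|+\Lambda\rho\,\ell^{-\alpha}\|\psi\|_w+(\ell\Lambda/\eta)^{1/2}\|\xi\|\Big). \tag{4.2}$$

It is essential that $W$ and $W'$ do not depend on $(\omega,y,x,\eta)$, because this keeps the majorants of Lemma 2.2 holomorphic in the $z_n$.

*Proof.* Choose barriers $X_i^\pm$ for $(\omega_0,y_0)$ at sites
$$n_R^-<\dots<n_0^-<A<n_0^+<\dots<n_R^+$$
in $J$. We arrange that their windows are at distance at least $c\ell$ from each other, from $A$ and from $J^c$. Let $\mathcal N$ be the union of the windows.

Put $X_i=X_i^--X_i^+$. This is the projection onto $[n_i^-,n_i^+)$ plus a bounded operator supported in $\mathcal N$. Hence $X_i$ and $D^*X_iD$ have norm at most $C\rho^{1/2}$ on $L^2(w)$.

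Let $\mathcal J_i=U^*X_iU-X_i$, and let $\mathcal J_i^0$ be its value at $(\omega_0,y_0)$. Define
$$W=\frac{1_Jw1_J+K^*1_Jw1_JK}{\ell}+\frac{K^*1_{\mathcal N}K}{\rho}+\sum_{i=0}^R\frac{|\mathcal J_i^0|}{\varepsilon},\qquad W'=X_RWX_R .$$
Both traces are bounded. By (4.1) and $\rho^2/\ell\le\varepsilon$, we have $\pm\mathcal J_i\le C\varepsilon W$.

Since $X_i=1_JX_i1_J$, we have $(1-1_JZK)X_i\psi=X_i\xi+1_JZK\mathcal J_i\psi$. Therefore
$$X_i\psi=G_JX_i\xi+(G_J-1)\mathcal J_i\psi. \tag{4.3}$$
By (2.1), $\|W^{1/2}G_J\|^2\le2\Lambda/\eta$.

Let $i<R$, let $u$ be a unit vector, and put $\phi=(G_J-1)^*W^{1/2}u$. Then $\|W^{1/2}\phi\|\le C\Lambda$, so
$$|\langle\phi,\mathcal J_iX_{i+1}\psi\rangle|\le C\Lambda\varepsilon\|W^{1/2}X_{i+1}\psi\|.$$
The operators $X_i$ and $1-X_{i+1}$ have supports at distance at least $c\ell$. So Lemma 2.1(3) gives
$$\begin{aligned}|\langle\phi,\mathcal J_i(1-X_{i+1})\psi\rangle|&=|\langle D^*X_iD\,1_JK\phi,\ K(1-X_{i+1})\psi\rangle|\\&\le C\rho\,\ell^{-1-\alpha}\|1_JK\phi\|_w\|\psi\|_w\le C\Lambda\rho\,\ell^{-1/2-\alpha}\|\psi\|_w.\end{aligned}$$
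By (4.3), the numbers $a_i=\|W^{1/2}X_i\psi\|$ satisfy
$$a_i\le C\Lambda\varepsilon\,a_{i+1}+C\Lambda\rho\,\ell^{-1/2-\alpha}\|\psi\|_w+C(\Lambda/\eta)^{1/2}\|\xi\|.$$
Iterate this inequality, and use $\|1_A\psi\|_w=\|1_AX_0\psi\|_w\le C\ell^{1/2}a_0$. ∎

### 4.3. The iteration theorem

**Lemma 4.4.** *There are $c_*\in(0,1]$ and $C_*\ge2$, depending only on $\alpha,\tau$, with the following property. For every $k>0$ there is $C_k$ such that*
$$\sigma(\eta')\le C_k\big(\max\{\sigma(\eta),\eta\}^k+\eta'^{\,c_*}\big)\qquad\text{whenever }\eta'\le\eta^{C_*}.$$

*Proof.* We may assume that $\varsigma=\max\{\sigma(\eta),\eta\}$ is small in terms of $k$. Let $\varepsilon=C\varsigma^{c_1}$ and $\rho=C\eta^{-C_1}$ be as in Lemma 4.2. Put $a=\min\{\alpha,1\}/8$, define $\ell$ by $\eta'=\ell^{-1-2a}$, and set $M=\lceil\ell^a\rceil$. Choose $C_*$ so large that $\rho\le\ell^a$ and $\varepsilon\ge\ell^{-1/2}$. All resolvents below are taken at $\eta'$, and $\psi=G\delta_0$.

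For $1\le i\le M$, consider the blocks
$$J_i=[8i\ell,(8i+4)\ell],\qquad A_i=[(8i+1)\ell,(8i+3)\ell],$$
and their reflections in the origin. Let $N=\lceil\ell\rceil$, and divide the $y$-circle into arcs of length $1/(2N)$. On each arc fix a point $y_0$, and let $W_i,W_i',\Lambda_i$ be given by Lemma 4.3 with $\omega_0=\omega$.

Apply Lemma 2.2 to $(W_i,J_i)$, with a constant threshold so large that the majorant satisfies $g_i(0)\le\frac1{20}$. By Lemma 2.3 with $p=y$, the bounded functions $\operatorname{Re}g_i$ are pairwise uncorrelated for the measure $\Phi_N(y-y_0)\,dx\,dy$. By Chebyshev's inequality, their average is below $\frac1{10}$ except with probability $C/M$.

Sum over the arcs and treat the reflected blocks in the same way. Outside a subset of $\mathbb T^2$ of measure $C/M$, at least half of the blocks on each side then satisfy $\Lambda_i\le C$.

Let $\lambda\ge1$. By (2.3) and (3.1), outside a further set of measure $C/\lambda$,
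$$\frac1M\sum_i\|W_i'^{1/2}\psi\|^2\le\lambda^2,\qquad\|1_{|n|\le12M\ell}\psi\|^2\le M\ell\lambda^2,\qquad\|\psi\|_w^2\le\lambda/\eta' ,$$
where the sum includes the reflected blocks. Hence on each side there is a block with $\Lambda_i\le C$ and $\|W_i'^{1/2}\psi\|^2\le2\lambda^2$. Let $A$ be the union of the two corresponding central intervals. By (4.2) with $\xi=0$,
$$\|1_A\psi\|_w^2\le C\ell\varepsilon^{2R}\lambda^2+C\rho^2\ell^{-2\alpha}\|\psi\|_w^2. \tag{4.4}$$

Let $X$ be an $\ell$-cutoff whose transition intervals are the middle halves of the two components of $A$. Put $\mathcal J=K^*XK-X$ and $r=1-\eta'$. Since $(1-X)\delta_0=0$, we have $\langle\psi,(1-X)\psi\rangle=r^2\langle K\psi,(1-X)K\psi\rangle$. This gives the flux bound
$$(1-r^2)\langle\psi,(1-X)\psi\rangle\le|\langle\psi,\mathcal J\psi\rangle|.$$
Split $\psi=1_A\psi+(1-1_A)\psi$. Lemma 2.1(4) and the self-adjointness of $\mathcal J$ give
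$$|\langle\psi,\mathcal J\psi\rangle|\le C\ell^{-1}\|1_A\psi\|_w^2+C\ell^{-1-\alpha}\|\psi\|_w^2 .$$
Combining these bounds with (4.4), we obtain
$$u_0=(1-r^2)\|\psi\|^2\le2\eta'M\ell\lambda^2+C\varepsilon^{2R}\lambda^2+C\rho^2\ell^{-1-\alpha}\lambda/\eta'\le C\lambda^2(\varepsilon^{2R}+\ell^{-a}).$$
Choosing $\lambda=(\varepsilon^{2R}+\ell^{-a})^{-1/3}$ yields $\sigma(\eta')\le C(\varepsilon^{2R}+\ell^{-a})^{1/3}$. It remains to take $R\ge3k/(2c_1)$. ∎

**Theorem 4.5.** *For $\omega\in\mathrm{DC}_{\tau,\gamma}$, we have $\sup_\eta\eta^{-c_*}\sigma(\eta)<\infty$.*

*Proof.* Take $k=2C_*$. By Theorem 3.1, we can choose $\eta_0$ so that $\varsigma_0=\max\{\sigma(\eta_0),\eta_0^{c_*/2}\}$ satisfies $\varsigma_0<1$ and $2C_k\varsigma_0\le1$. Put $\eta_{j+1}=\eta_j^{C_*}$ and $\varsigma_{j+1}=\varsigma_j^{C_*}$. If $\sigma(\eta_j)\le\varsigma_j$, then Lemma 4.4 gives
$$\sigma(\eta_{j+1})\le2C_k\varsigma_{j+1}^2\le\varsigma_{j+1}.$$
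Thus $\sigma(\eta_j)\le\varsigma_j=\eta_j^{c_0}$ for all $j$, where $c_0=c_0(\omega)>0$. For $\eta_{j+2}<\eta'\le\eta_{j+1}$, apply Lemma 4.4 once more, with $\eta=\eta_j$ and $k=c_*C_*^2/c_0$. This gives $\sigma(\eta')\le C\eta'^{\,c_*}$. ∎

## 5. Proof of Theorem 1.1

Estimates for Lebesgue-typical $x$ do not suffice, because the spectral measures are singular. We now prove estimates with respect to the spectral measures themselves.

### 5.1. Setting

In setting (II) let $\Omega=\mathbb T$. In setting (I) fix an integer $k$ and let
$$\Omega=\{\omega\in\mathrm{DC}_{2,1/k}:\ \sigma(\eta)\le k\eta^{c_*}\text{ for all }\eta\}.$$
These sets are closed, and by Theorem 4.5 their union over $k$ has full measure.

Fix $m\in\mathbb Z$ and $0<\nu\le\min\{\alpha,1\}/4$. By Lemma 4.2 there is $b=b(\alpha,\tau,\nu)\in(0,\nu]$ such that $\mathbf B(L^{-b},L^\nu)$ holds for all large $L$, uniformly over the frequencies under consideration. Fix $R\ge(2\alpha+1)/b$.

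From now on $L$ and $\eta$ are powers of $2$, and $L$ is large, in particular $L\ge8|m|$. Let $N=L^2/8$ in setting (I) and $N=L/4$ in setting (II). Divide the $p$-circle into arcs of length $1/(2N)$, and choose a reference point of $\Omega$ in each arc that meets $\Omega$.

On each such arc, Lemma 4.3 applies with $\ell=L$ to
$$A^\pm=\pm[L,2L),\qquad J^\pm=\pm[L/2,4L].$$
Let $\Lambda(L,\eta)$ be the larger of the two resulting quantities $\Lambda$. It is a function of $(p,x)\in\Omega\times\mathbb T$. Put $A_L=A^+\cup A^-$, $J_L=J^+\cup J^-$, and
$$\psi=\psi_\eta=G\delta_m.$$

Suppose that $\eta'\ge\eta$ and $\Lambda(L,\eta')\le L^{b/2}$. Apply (4.2) at $\eta'$ to $\psi_\eta$. Since $\psi_\eta$ solves the homogeneous equation at $\eta$ on $J_L$, we have $\|\xi\|\le2(\eta'-\eta)\|1_{J_L}\psi\|$. Hence
$$\|1_{A_L}\psi\|_w\le CL^{-\alpha+2\nu}\|\psi\|_w+C\Big(\frac{L\,\Lambda(L,\eta')}{\eta'}\Big)^{1/2}(\eta'-\eta)\,\|1_{J_L}\psi\|. \tag{5.1}$$

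Let $\mathbb P$ be the measure $d\mu_m(x)\,dp$ on $\Omega\times\mathbb T$. Call a function $\mathsf C\ge1$ on this space *tempered* if $\mathbb P(\mathsf C>\lambda)\le C\lambda^{-c}$ for some $c>0$. The exponents $c$ below depend only on $\alpha,\tau,\nu$.

### 5.2. Sampling by the spectral measure

**Lemma 5.1.** *Let $H\ge1$, $\lambda\ge2$ and $L^{-\alpha}\le\delta\le1$. The event*
$$\|\psi\|_w^2\le H\|\psi\|^2,\qquad\|1_{|n|\ge L/16}\psi\|_w\le\delta\|\psi\|_w,\qquad\Lambda(L,\eta)\ge\lambda$$
*has $\mathbb P$-measure at most $C\Theta/\lambda$, where $\Theta=1+\delta H/(\eta L)$. If $\delta=1$, the second condition may be omitted.*

*Proof.* We compare $u_m$ with a weakly absorbing system on $I=[-L/4,L/4]$. Let $v=v_L$ and
$$T=1_IZ(1-\delta v)K,\qquad F=(1-T)^{-1},\qquad f=2\langle\delta_m,F\delta_m\rangle-1 .$$
Then $f$ is holomorphic in $(z_n)_{n\in I}$ and $f(0)=1$. For $\phi=Z^*1_IF^*\delta_m$, (2.1) gives
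$$\operatorname{Re}f\ge\|\phi\|^2-\|(1-\delta v)\phi\|^2\ge\delta\|\phi\|_v^2 .$$

Let $X$ be an $L$-cutoff supported in $I$ and equal to $1$ on $[-L/8,L/8]$. Then
$$(1-T)X\psi=\delta_m+1_IZ\big([X,K]\psi+\delta vKX\psi\big).$$
Apply $F$ and take the $m$-th coordinate. On our event, parts (2) and (4) of Lemma 2.1 give
$$u_m\le\operatorname{Re}f+C\delta L^{-1/2}\|\phi\|_v\|\psi\|_w\le\operatorname{Re}f+C\Big(\frac{\delta H}{\eta L}\,u_m\operatorname{Re}f\Big)^{1/2}.$$
Here we used $\|\psi\|^2\le u_m/\eta$. Thus $u_m\le C\Theta\operatorname{Re}f$. For $\delta=1$, the second condition holds up to a constant by Lemma 2.1(2), which is all this argument needs.

Fix an arc, with reference point $p_0$, and one of the two blocks $J^\pm$. Let $g$ be the majorant of Lemma 2.2 for this block with threshold $\lambda/2$, so that $g(0)\le C/\lambda$. For fixed $p$, let $\mathcal E_p$ be the set of $x$ in our event for which this block has $\Lambda\ge\lambda$.

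Both $\operatorname{Re}f$ and $\operatorname{Re}g$ are nonnegative harmonic functions of $re(x)$. For $x_0\in\mathcal E_p$, Harnack's inequality gives
$$\mu_m([x_0-\eta,x_0+\eta])\le C\eta\,u_m(x_0)\le C\Theta\int_{x_0-\eta}^{x_0+\eta}\operatorname{Re}f\,\operatorname{Re}g\,dx .$$
Summing over a maximal $\eta$-separated subset of $\mathcal E_p$, we get
$$\mu_m(\mathcal E_p)\le C\Theta\int_{\mathbb T}\operatorname{Re}f\,\operatorname{Re}g\,dx.$$
The values of $h$ on $I$ and on the block are separated by at least $N$. The indicator of the arc is at most $CN^{-1}\Phi_N(p-p_0)$. By Lemma 2.3, the integral of $\mu_m(\mathcal E_p)$ over the part of the arc in $\Omega$ is at most $C\Theta/(N\lambda)$. Sum over the arcs and the two blocks. ∎

### 5.3. Control of the weighted norm

To use Lemma 5.1, we must show that $\psi$ does not concentrate at the singularities of $V$.

**Lemma 5.2.** *For every $\beta>0$ there is a tempered $\mathsf C$ such that*
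$$\|\psi_\eta\|_w^2\le\mathsf C\,\eta^{-\beta}\|\psi_\eta\|^2\qquad\text{for all }\eta. \tag{5.2}$$
*Moreover, for every $\beta,\epsilon>0$ there is a tempered $\mathsf L$ such that*
$$\Lambda(L,\eta)\le L^\epsilon\big(1+\eta^{-1-\beta}/L\big)\qquad\text{for }L\ge\mathsf L,\ \eta\ge L^{-2}. \tag{5.3}$$

*Proof.* *Step 1: (5.2) holds for $\beta=2/b$.* We always have $\Lambda(L,\eta)\le C/\eta$. So (5.1) applies with $\eta'=\eta$ to all $L\ge L_*$, where $L_*\asymp\eta^{-2/b}$ is large. Summing over these $L$ gives
$$\|\psi\|_w\le CL_*^{1/2}\|\psi\|+\tfrac12\|\psi\|_w.$$
Since $\|\psi\|_w<\infty$, the claim follows.

*Step 2: (5.2) implies (5.3) with the same $\beta$.* On the set $\{\mathsf C\le L^{\epsilon/2}\}$, use Lemma 5.1 with $\delta=1$ and $H=L^{\epsilon/2}\eta^{-\beta}$. There are $O(\log L)$ values of $\eta$. So the inequality in (5.3) fails at scale $L$ with measure at most
$$\mathbb P(\mathsf C>L^{\epsilon/2})+CL^{-\epsilon/2}\log L\le CL^{-c}.$$
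The scale beyond which it never fails is therefore tempered. Below we enlarge $\mathsf L$ by constants when convenient.

*Step 3: (5.3) improves $\beta$.* Let $\epsilon\le b/8$. Given $\eta$, put $L_*=\eta^{-(1+\beta)/(1+b/4)}$.

If $L\ge\max\{L_*,\mathsf L\}$, then $\eta\ge L^{-2}$ and $\Lambda(L,\eta)\le2L^{\epsilon+b/4}\le L^{b/2}$. We use (5.1) with $\eta'=\eta$.

If $\mathsf L\le L<L_*$, choose $\eta_L\in[L^{-1/(1+\beta)},2L^{-1/(1+\beta)})$ and put $\eta'=\max\{\eta,\eta_L\}$. Then $\Lambda(L,\eta')\le2L^\epsilon$. The last term of (5.1) is at most $C(L^{1+\epsilon}\eta_L)^{1/2}\|\psi\|$.

Summing over $L\ge\mathsf L$ as in Step 1, we obtain
$$\|\psi\|_w^2\le C\big(\mathsf L+L_*^{\beta/(1+\beta)+\epsilon}\big)\|\psi\|^2 .$$
This is (5.2) with exponent $(\beta+\epsilon(1+\beta))/(1+b/4)$. For small $\epsilon$, this exponent is at most $\beta/(1+b/8)$. Finitely many repetitions of Steps 2 and 3 reach any prescribed $\beta>0$. ∎

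### 5.4. Below the level spacing

**Lemma 5.3.** *There is a tempered $\mathsf C_1$ such that, for all $\eta$ and all $L\ge1$,*
$$\|1_{|n|\ge L}\psi_\eta\|\le\mathsf C_1L^{-\alpha+2\nu}\|\psi_\eta\|. \tag{5.4}$$

*Proof.* Use Lemma 5.2 with $\beta=\epsilon=b/32$. Put $\vartheta=b/8$ and choose $\eta_L\in[L^{-1-\vartheta},2L^{-1-\vartheta})$. Note that $(1+\vartheta)(1+\beta)\le1+b/4$. By (5.3),
$$\Lambda(L',\eta)\le L'^{\,b/2}\qquad\text{for }L'\ge L/16\ge\mathsf L\text{ and }\eta\ge\eta_L. \tag{5.5}$$
Summing (5.1) over these $L'$, with $\eta'=\eta=\eta_L$, gives
$$\|1_{|n|\ge L/16}\psi_{\eta_L}\|_w\le L^{-\nu}\|\psi_{\eta_L}\|_w.$$

On the set $\{16\mathsf L\le L,\ \mathsf C\le L^{\nu/2}\}$ we can therefore apply Lemma 5.1 at $\eta_L$, with $\delta=L^{-\nu}$ and $H=L^{\nu/2}\eta_L^{-\beta}$. Here $\Theta\le1+L^{-\nu/2+b/4}\le2$. It follows that
$$\mathbb P\big(\Lambda(L,\eta_L)>L^{\vartheta/2}\big)\le CL^{-c}.$$
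So there is a tempered $\mathsf L_1\ge16\mathsf L$ such that $\Lambda(L,\eta_L)\le L^{\vartheta/2}$ for all $L\ge\mathsf L_1$.

Now let $\eta$ be arbitrary and $L\ge\mathsf L_1$. Apply (5.1) with $\eta'=\max\{\eta,\eta_L\}$, using (5.5) if $\eta\ge\eta_L$. We get
$$\|1_{A_L}\psi\|_w\le CL^{-\alpha+2\nu}\|\psi\|_w+CL^{-\vartheta/4}\|1_{J_L}\psi\|.$$
Summing over $L\ge\mathsf L_1$ gives $\|\psi\|_w\le C\mathsf L_1^{1/2}\|\psi\|$. Summing from a given $L\ge\mathsf L_1$ shows that $t(L)=\|1_{|n|\ge L}\psi\|$ satisfies
$$t(L)\le C\mathsf L_1^{1/2}L^{-\alpha+2\nu}\|\psi\|+CL^{-\vartheta/4}\,t(L/2).$$
Iterating $j=\lceil4\alpha/\vartheta\rceil$ times proves (5.4) for $L\ge2^j\mathsf L_1$. For smaller $L$ the bound is trivial with $\mathsf C_1=C\mathsf L_1^{1/2+\alpha}$. ∎

*Proof of Theorem 1.1.* For almost every $p\in\Omega$, the function $\mathsf C_1$ is finite for $\mu_m$-almost every $x$. Also $\liminf_{\eta\to0}u_m>0$ for $\mu_m$-almost every $x$, since the lower derivative of a measure is positive almost everywhere with respect to that measure. At such $x$ we have $\|\psi_\eta\|\to\infty$.

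By (5.4), the unit vectors $\psi_\eta/\|\psi_\eta\|$ form a precompact set. Every limit point as $\eta\to0$ is an eigenvector with eigenvalue $e(-x)$. There are only countably many eigenvalues, so $\mu_m$ is pure point. As $m$ was arbitrary, $U$ has pure point spectrum.

Let $\Pi_x$ be the eigenprojection for $e(-x)$. Since $\eta\psi_\eta\to\Pi_x\delta_m$, (5.4) gives, at every atom $x$ of $\mu_m$,
$$\|1_{|n|\ge L}\Pi_x\delta_m\|\le\mathsf C_1L^{-\alpha+2\nu}\|\Pi_x\delta_m\|. \tag{5.6}$$
Let $\nu$, and the decrease of $\alpha$ in Lemma 2.1, tend to zero along a sequence. For almost every $p$, all vectors $\Pi_x\delta_m$ then have the decay claimed in the theorem. They span a dense subspace of each eigenspace, so the Gram–Schmidt process gives the required basis. ∎

## 6. Proof of Theorem 1.2

Fix $\nu$ as in §5, put $a=\alpha-2\nu>0$, and choose $\epsilon>0$ with $\epsilon+\epsilon/a\le a/2$. Let $\mathcal S_L$ be the set of atoms of $\mu_m$ at which $\mathsf C_1\le L^\epsilon$.

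The normalized vectors $\Pi_x\delta_m$, $x\in\mathcal S_L$, are orthonormal. By (5.6), each has at least half of its mass in $\{|n|\le CL^{\epsilon/a}\}$. Hence $\#\mathcal S_L\le CL^{\epsilon/a}$.

Decompose $\delta_m$ according to $\mathcal S_L$ and its complement, and use (5.6) again. This gives
$$\sup_t\|1_{|n|\ge L}U^t\delta_m\|\le\mu_m\{\mathsf C_1>L^\epsilon\}^{1/2}+CL^{-a/2}.$$
Since $\mathsf C_1$ is tempered,
$$\int_\Omega\sup_t\|1_{|n|\ge L}U^t\delta_m\|^2\,dp\le CL^{-c},$$
where $c>0$ does not depend on $m$ or $\Omega$. Summing over dyadic $L$ proves the theorem for $\delta_m$ with any $q<c$. Finitely supported vectors follow by linearity. ∎

## 7. Proof of Theorem 1.3

For the sawtooth potential, $K(m,n)=c_\kappa/(n-m+\kappa)$, where $c_\kappa=(e(\kappa)-1)/(2\pi i)$. Put $\mathcal R_\zeta=(\hat n-\zeta)^{-1}$ for $\zeta\notin\mathbb R$. Then
$$(\mathcal R_{\zeta+\kappa}K-K\mathcal R_\zeta)(m,n)=\frac{c_\kappa}{(m-\zeta-\kappa)(n-\zeta)} .$$
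Hence $\mathcal R_{\zeta+\kappa}U-U\mathcal R_\zeta$ has rank one. This forces localized eigenvectors to repel strongly.

**Lemma 7.1.** *Let $\varepsilon>0$ be small and $L\ge|\kappa|$. Let $\psi_1,\psi_2$ be orthonormal eigenvectors of $U$ with eigenvalues $\lambda_1,\lambda_2$. Suppose that $\|1_{|n-n_j|>\varepsilon L}\psi_j\|\le\varepsilon$ for some $|n_j|\le L$. Then $|\lambda_1-\lambda_2|\ge c/(\varepsilon L)$, where $c>0$ depends only on $\kappa$.*

*Proof.* Let $\zeta=iL$, $f_1(n)=L/(n-\zeta)$ and $f_2(n)=L^2/((n-\zeta)(n-\zeta-\kappa))$. The matrix
$$M_{jk}=L^2\langle\psi_j,(\mathcal R_{\zeta+\kappa}U-U\mathcal R_\zeta)\psi_k\rangle=L(\lambda_k-\lambda_j)\langle\psi_j,f_1(\hat n)\psi_k\rangle+\kappa\lambda_k\langle\psi_j,f_2(\hat n)\psi_k\rangle$$
has rank at most one. The functions $f_i$ are bounded by $1$ and have Lipschitz constant $C/L$. So $\|(f_i(\hat n)-f_i(n_k))\psi_k\|\le C\varepsilon$. Consequently
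$$|M_{jj}|\ge c,\qquad|M_{12}|,\ |M_{21}|\le C\varepsilon\,(L|\lambda_1-\lambda_2|+1).$$
The identity $M_{11}M_{22}=M_{12}M_{21}$ gives the claim. ∎

Taking $n_j=0$ and $L$ large shows in particular that all eigenvalues are simple.

*Proof of Theorem 1.3.* Fix $\omega$ and $c_0>0$. Let $Y$ be the set of $y$ for which $U_{\omega,y}$ has a unit eigenvector with $|\psi(0)|\ge c_0$. Let $Y_{\varepsilon,\rho}$ be the subset where this eigenvector can be chosen with $\|1_{|n|\le\rho}\psi\|^2\ge1-\varepsilon^2$. Both sets are closed, by weak compactness.

Suppose that $\delta=\operatorname{mes}Y>0$. Given $\varepsilon$, choose $\rho\ge1$ with $\operatorname{mes}Y_{\varepsilon,\rho}\ge\delta/2$, and take a large integer $L\ge\rho/\varepsilon$. By averaging, there is $y$ such that $y+2n\omega\in Y_{\varepsilon,\rho}$ for at least $\delta L$ sites $|n|\le L$.

By (2.2), each such site gives a unit eigenvector of $U_{\omega,y}$ that is localized near $n$ and satisfies $|\psi(n)|\ge c_0$. One eigenvector arises from at most $c_0^{-2}$ sites. We thus obtain at least $c_0^2\delta L$ distinct eigenvalues on the unit circle. By Lemma 7.1 they are $c/(\varepsilon L)$-separated, which is impossible for small $\varepsilon$.

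Hence $Y$ has measure zero for every $c_0$. By (2.2), for almost every $y$ every eigenvector vanishes at every site, so there are no eigenvectors. ∎

## Appendix

*Proof of Lemma 2.1.* Let $\alpha_0>0$ be the original exponent and fix $0<\alpha<\alpha_0$. Smooth functions act by composition on $B^{s}_{1,\infty}\cap L^\infty$ for $s>0$ [BCD11, Theorem 2.87], and $B^{1+\alpha_0}_{1,\infty}(\mathbb T)\subset L^\infty$. So $K\in B^{1+\alpha_0}_{1,\infty}$. We may therefore write
$$K=\sum_{j\ge0}K_j,\qquad\deg K_j\le2^j,\qquad\|K_j\|_{L^1}\le C2^{-j(1+\alpha_0)}.$$
The function $V$ has a decomposition of the same kind.

Bernstein's inequalities give $\|K_j\|_{L^a}\le C2^{-j(\alpha_0+1/a)}$ for $1\le a\le\infty$, and $\|K_j'\|_{L^a}\le C2^j\|K_j\|_{L^a}$. Hence, for $a>1$ close to $1$,
$$g=1+|K'|+\sum_j2^{j(1+\alpha)}|K_j|\in L^a(\mathbb T).$$
Let $\mathsf M$ be the Hardy–Littlewood maximal operator. Following Rubio de Francia, set
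$$w=\sum_{k\ge0}\frac{\mathsf M^kg}{(2\|\mathsf M\|_{L^a\to L^a})^k}.$$
Then $w\in L^a$, $w\ge g$ and $\mathsf Mw\le Cw$. Consequently $\mathsf Mv\le Cv$, uniformly in $\ell$.

(1) The bounds on the Fourier coefficients and on $V'$ follow from the decompositions. For finite $A,B$ we have $\|1_AK_j1_B\|_{\rm tr}\le(|A||B|)^{1/2}\|K_j\|_{L^1}$, by factoring $K_j$ through $|K_j|^{1/2}$. The commutator $[P,K_j]$ is supported in $[-2^j,2^j]$, so its trace norm is at most $C2^{-j\alpha}$. Sum over $j$. The same argument applies to $V$.

(2) The weights $w$ and $v$ are uniformly in $A_1\subset A_2$. By the Hunt–Muckenhoupt–Wheeden theorem [HMW73], $P$ is bounded on $L^2$ of such a weight, with a bound depending only on the $A_2$ constant. The same holds for $P_n=S^nPS^{-n}$, and hence for projections onto intervals. An $\ell$-cutoff is an average of such projections.

(3) We may replace $K$ by $\sum_{2^j\ge c\ell}K_j$. This function is bounded both by $C\ell^{-1-\alpha}w$ and by $C\ell^{-\alpha}$, hence by $C\ell^{-\alpha}v$.

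(4) The operator $X$ is convolution in $\theta$ with a kernel $k$. Summation by parts gives
$$\|\theta\|_{\mathbb T}\,|k(\theta)|\le C(1+\ell\|\theta\|_{\mathbb T})^{-2}.$$
We have $|K(\theta)-K(\theta')|\le C\|\theta-\theta'\|_{\mathbb T}\,\mathsf Mg(\theta)$. Also $K$ is Hölder continuous, since $K'\in L^a$. Therefore
$$\int|k(\pm(\theta-\theta'))|\,|K(\theta)-K(\theta')|\,d\theta'\le C\min\{1,w(\theta)/\ell\}.$$
By the Cauchy–Schwarz inequality, $|\langle\phi,[X,K]\psi\rangle|\le C\|\phi\|_v\|\psi\|_v$. We apply this bound to $1_A\psi$.

Finally, write $(1-1_A)\psi=\psi_1+\psi_0$, where $\chi=j$ within distance $c\ell$ of the support of $\psi_j$. Then $[X,K]\psi_1=(X-1)K\psi_1$ and $[X,K]\psi_0=XK\psi_0$. Both terms are estimated by (2) and (3). ∎
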